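\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[Approximate conjugacy of subfactors]{Approximate conjugacy of finite index subfactors of the AFD factor of type $\mathrm{II}_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be an extremal subfactor of index $\lambda\geq 16$ of the AFD factor $R$ of type $\mathrm{II}_1$.
We determine all finite index subfactors which are limits of unitary conjugates of $N$.
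The answer depends only on the two indices, and the possible indices of the limits are given by an interval and a discrete series.
In particular, the index is a complete invariant for approximate unitary conjugacy of such subfactors, with no amenability assumption on their standard invariants.
We deduce this from an embedding theorem: every AFD Markov inclusion of index $\lambda$ embeds, as a nondegenerate commuting square, into the ultrapower of every extremal subfactor of index $\lambda$.
The main step is a second variation argument which produces biunitary matrices.
\end{abstract}

\maketitle

\section{Introduction}
This paper determines when a finite index subfactor of the AFD factor $R$ of type $\mathrm{II}_1$ can be approximated by unitary conjugates of a given extremal subfactor of index at least $16$ (Theorem \ref{main}).
Here subfactors converge if their conditional expectations converge pointwise.

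We begin with the origin of the problem.
Classification theorems for actions on AFD factors start from approximate unitary equivalence.
Masuda--Tomatsu \cite{MT} characterized the approximately inner endomorphisms of finite index, and Shimada \cite{S} characterized when $\Ad u_n\circ\rho\to\sigma$ for two finite index endomorphisms of an AFD factor of type III.
Their topology is that of strong convergence of the isometries which implement the endomorphisms.
It does not control the ranges.
For example, on $R$ every endomorphism is a pointwise limit of inner automorphisms.
To compare the subfactors themselves, we have to ask for strong$^*$ convergence of the isometries.

For exact conjugacy of subfactors, amenability is decisive.
Popa \cite{P2} classified strongly amenable subfactors by their standard invariants, and Tomatsu \cite{T} classified centrally free actions of amenable tensor categories.
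Without amenability, uncountably many subfactors of $R$ can share one standard invariant (Bisch--Nicoara--Popa \cite{BNP}, Brothier--Vaes \cite{BrV}).
We show that approximate conjugacy behaves very differently.
Any two extremal subfactors of $R$ with the same index $\lambda\geq16$ are limits of unitary conjugates of each other.
More generally, a subfactor of index $\mu$ is such a limit if and only if
\[
\mu\in\Big\{\lambda,\ \lambda-1,\ \lambda-\frac{\lambda}{\lambda-1},\ \dots\Big\}
\quad\text{or}\quad \mu\leq\frac{\lambda+\sqrt{\lambda^2-4\lambda}}{2}.
\]

The necessity of this condition follows from Popa's restriction on relative dimensions of projections \cite{P1}.
The new part is the sufficiency, which is a problem of constructing commuting squares with prescribed sides (see Popa \cite{P5} for problems of this kind).
We solve it in the ultrapower of an arbitrary extremal subfactor of index at least $16$, which need not be AFD (Theorem \ref{embedding}).
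The closest result that we know is that of C\'aceres \cite{C}, who shows that the scalars occurring as expectations of single projections in an extremal inclusion depend only on the index, and leaves partitions of unity open.
Our theorem concerns whole inclusions, at the price of passing to the ultrapower.
It also answers Popa's question on orthonormal bases of unitaries \cite{P4} in the ultrapower, for all integer indices at least $16$ (Corollary \ref{basis}).

A nondegenerate commuting square is given by a biunitary, that is, a unitary matrix $z$ whose entrywise adjoint $\bar z$ is also unitary.
We minimize $\|z_0-\bar z_1\|_2$ over pairs of unitary matrices in a two-coloured version of the construction of Guionnet--Jones--Shlyakhtenko \cite{GJS}, and show that the second variation at a minimum forces $z_0=\bar z_1$.
Related minimization procedures for scalar matrices were studied numerically in \cite{BN, RAL}.
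The use of the second variation is modelled on stability arguments for Yang--Mills fields \cite{BL}, and our test vectors are related to the shift on the quantum Cayley tree used by Brannan--Vergnioux \cite{BV}.
The bound $16$ enters only in the estimates of Lemma \ref{recursion}.
We do not know whether the results hold for $4<\lambda<16$, and we do not treat factors of type III.

\section{Preliminaries}
\subsection{Notations}
We write $\tau$ for a given faithful normal tracial state and $E_Q$ for the $\tau$-preserving expectation onto a subalgebra $Q$.
We fix a free ultrafilter $\omega$ on $\mathbf N$.

A \emph{basis} of a tracial inclusion $Q\subset P$ is a finite family $\{m_l\}$ in $P$ with $x=\sum_l m_lE_Q(m_l^*x)$ for all $x\in P$ (see \cite{PP}).
We do not require orthogonality.
The inclusion is \emph{Markov of index $\lambda$} if it has a basis with $\sum_l m_lm_l^*=\lambda$.
Inclusions of $\mathrm{II}_1$ factors of index $\lambda$ are examples.
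So are connected finite dimensional inclusions with their Markov traces, and then $\lambda$ is the squared norm of the inclusion graph.
An inclusion $N\subset M$ of $\mathrm{II}_1$ factors of index $\lambda$ is \emph{extremal} if the traces of $M$ and $N'$ agree on $N'\cap M$, that is, if
\begin{equation}\label{extremal}
\sum_l m_lxm_l^*=\lambda\tau(x)\qquad(x\in N'\cap M).
\end{equation}
Irreducible subfactors are extremal, and amplification preserves extremality.

\begin{lemm}\label{frame}
\textup{(1)} An extremal inclusion $N\subset M$ of index $\lambda$ has bases for which the operator norm of $\sum_l m_l^*m_l-\lambda$ is arbitrarily small.

\textup{(2)} An ultraproduct of extremal inclusions of index $\lambda$ is extremal of index $\lambda$.
\end{lemm}
\begin{proof}
(1) Take a basis and set $b=\sum_l m_l^*m_l$.
By (\ref{extremal}), $E_{N'\cap M}(b)=\lambda$.
Popa's relative Dixmier theorem \cite{P3} says that, for an inclusion of finite index, the norm closed convex hull of $\{v^*bv\mid v\in\mathcal U(N)\}$ meets $N'\cap M$.
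So some convex combination $\sum_i t_iv_i^*bv_i$ is close to $\lambda$ in norm.
The family $\{t_i^{1/2}m_lv_i\}_{i,l}$ is the required basis.

(2) The inclusions have bases of a common size \cite{PP}, and these give a basis of the ultraproduct.
Since $\|x-E_{N'\cap M}(x)\|_2\leq\sup_{v\in\mathcal U(N)}\|[v,x]\|_2$, the relative commutant of the ultraproduct is the ultraproduct of the relative commutants.
Hence (\ref{extremal}) passes to the limit.
\end{proof}

\subsection{The strong$^*$ topology on endomorphisms}
Endomorphisms of $R$ are unital.
The index of an endomorphism $\rho$ is $[R:\rho(R)]$, and $\rho$ is extremal if $\rho(R)\subset R$ is.
On $L^2(R)$, the map $\rho$ is an isometry with adjoint $\phi_\rho:=\rho^{-1}\circ E_{\rho(R)}$.
We say that $\rho_n\to\sigma$ \emph{strongly$^*$} if
\[
\|\rho_n(x)-\sigma(x)\|_2+\|\phi_{\rho_n}(x)-\phi_\sigma(x)\|_2\to0\qquad(x\in R).
\]

\subsection{Jones--Wenzl projections}
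For $\lambda>4$, write $\delta=\sqrt\lambda=q+q^{-1}$ with $0<q<1$, and set
\[
[n]:=\frac{q^{-n}-q^n}{q^{-1}-q},\qquad \beta_n:=\frac{[n+2]}{[n+1]}.
\]
The sequence $\beta_n$ decreases from $\delta$ to $q^{-1}$, and $[n][n+2]=[n+1]^2-1$.
We use Temperley--Lieb diagrams with loop value $\delta$.
The Jones--Wenzl projection $f_n$ on $n$ strings is killed by every cap on two adjacent strings and has trace $[n+1]$ (see \cite{W}).
Closing the leftmost or the rightmost string of $f_{n+1}$ gives $\beta_nf_n$.
If $e$ is the cup-cap on the last two strings, then
\begin{align}
f_{n+1}\otimes1-f_{n+2}&=\beta_n^{-1}(f_{n+1}\otimes1)\,e\,(f_{n+1}\otimes1),\label{wenzl}\\
(f_n\otimes1)(1\otimes f_n)(f_n\otimes1)&=f_{n+1}+[n]^{-2}(f_n\otimes1-f_{n+1})\qquad(n\geq1).\label{angle}
\end{align}
The first formula is Wenzl's recursion.
The two sides of the second lie in the span of $f_{n+1}$ and $f_n\otimes1$, agree on the range of $f_{n+1}$, and have trace $[n+1]^2/[n]$.

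\section{The main theorem}
Set $\lambda_n:=\delta\beta_n$, so that
\[
\lambda_0=\lambda,\qquad\lambda_{n+1}=\lambda-\frac{\lambda}{\lambda_n},\qquad
\lambda_n\searrow\lambda_\infty:=\frac{\lambda+\sqrt{\lambda^2-4\lambda}}2 .
\]

\begin{theo}\label{main}
Let $\rho$ be an extremal endomorphism of $R$ of finite index $\lambda\geq16$, and let $\sigma$ be any endomorphism of $R$ of finite index $\mu$.
The following conditions are equivalent.

\textup{(1)} Either $\mu\leq\lambda_\infty$, or $\mu=\lambda_n$ for some $n\geq0$.

\textup{(2)} There are unitaries $u_n\in R$ such that $\Ad u_n\circ\rho\to\sigma$ strongly$^*$.

\textup{(3)} There are unitaries $u_n\in R$ such that $\|E_{u_n\rho(R)u_n^*}(x)-E_{\sigma(R)}(x)\|_2\to0$ for all $x\in R$.
\end{theo}

We will derive it from the following theorem, in which $M$ need not be AFD.

\begin{theo}\label{embedding}
Let $Q\subset P$ be a Markov inclusion of index $\lambda\geq16$, where $P$ is AFD with separable predual.
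Let $N\subset M$ be an extremal inclusion of $\mathrm{II}_1$ factors of index $\lambda$.
Then there is a unital trace preserving embedding $\theta:P\to M^\omega$ with
\[
E_{N^\omega}\circ\theta=\theta\circ E_Q .
\]
It sends each basis of $Q\subset P$ to a basis of $N^\omega\subset M^\omega$.
\end{theo}

Every finite index subfactor of $R$ is the range of an endomorphism, so Theorem \ref{main} has the following consequence.

\begin{cor}
Two extremal subfactors of $R$ of finite indices at least $16$ are limits of unitary conjugates of each other if and only if their indices are equal.
\end{cor}

\begin{cor}\label{basis}
Let $N\subset M$ be an extremal inclusion of $\mathrm{II}_1$ factors of integer index $n\geq16$, and let $G$ be any group of order $n$.
Then there is a unitary representation of $G$ in $M^\omega$ which is an orthonormal basis of $M^\omega$ over $N^\omega$.
\end{cor}
\begin{proof}
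Apply Theorem \ref{embedding} to $\mathbf C\subset\mathbf C[G]$.
\end{proof}

The implication (2) $\Rightarrow$ (3) of Theorem \ref{main} is clear from $E_{\rho(R)}=\rho\circ\phi_\rho$.
For the other two implications, we restate condition (1).
Define
\[
\alpha_0:=1-\frac\mu\lambda,\qquad\alpha_{n+1}:=1-\frac1{\lambda\alpha_n},
\]
and stop the sequence if it reaches $0$.

\begin{lemm}\label{sequence}
Condition \textup{(1)} of Theorem \ref{main} holds if and only if no $\alpha_n$ is negative.
In this case the nonzero $\alpha_n$ lie in a compact subset of $(0,1)$.
\end{lemm}
\begin{proof}
The function $h(\alpha)=1-1/(\lambda\alpha)$ is increasing on $(0,1)$.
Set $\eta_n=1-\lambda_n/\lambda$ for $0\leq n\leq\infty$.
Then $\eta_0=0$, $h(\eta_{n+1})=\eta_n$, and $h$ is negative on $(0,\eta_1)$.
So the orbit of $\eta_n$ stops at $0$, while the orbit of a point of $(\eta_n,\eta_{n+1})$ has a negative term.
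The orbit of a point of $[\eta_\infty,1)$ converges monotonically to one of the fixed points $\eta_\infty$ and $1-\eta_\infty$.
\end{proof}

\begin{proof}[Proof of implication \textup{(3)} $\Rightarrow$ \textup{(1)} of Theorem \ref{main}]
The embedding $\theta:R\to R^\omega$ given by $\theta(x)=(u_n^*xu_n)_n$ satisfies
\begin{equation}\label{square}
E_{\rho(R)^\omega}\circ\theta=\theta\circ E_{\sigma(R)} .
\end{equation}
Let $\{m_l\}$ be a basis of $\sigma(R)\subset R$ and $e$ the Jones projection of $\rho(R)^\omega\subset R^\omega$.
By (\ref{square}), $1-\sum_l\theta(m_l)e\theta(m_l)^*$ is a projection of $\langle R^\omega,e\rangle$.
Its expectation onto $R^\omega$ is $\alpha_0$.

We now recall why this restricts $\alpha_0$ (see \cite{P1}).
Let $A\subset B$ be $\mathrm{II}_1$ factors with index $\lambda$, and let $p\in B$ be a projection such that $E_A(p)$ is a scalar $\alpha>0$.
Then $p-\alpha^{-1}pe_Ap$ is a projection of $p\langle B,e_A\rangle p$.
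Its expectation onto $pBp$, which is again a subfactor of index $\lambda$, is $(1-1/(\lambda\alpha))p$.
By induction no $\alpha_n$ is negative.
\end{proof}

The rest of the paper proves Theorem \ref{embedding} and the implication (1) $\Rightarrow$ (2).
In Sections \ref{circular} and \ref{variation} we find polynomials in circular matrices which are almost biunitary.
They depend only on $\lambda$.
In Section \ref{transfer} we build such circular matrices from the two given inclusions and evaluate the polynomials on them.

\section{Circular matrices of size $\delta$}\label{circular}
For an integer $\delta$, we would like to work with $\delta\times\delta$ matrices with free circular entries, and with the expressions obtained by contracting row indices with row indices and column indices with column indices, without crossings.
The following construction makes sense of this for real $\delta$.

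Let $\cD$ be the product of two copies of the shaded Temperley--Lieb category.
Its morphisms are linear combinations of pairs $g\boxtimes h$ of diagrams, drawn in colours $1$ and $2$.
Strings of different colours cross freely.
Let $E$ be a string of colour $1$ with the shading $+$ on its left, and $F$ a string of colour $2$ with the shading $+$ on its right.
Let $\cG_0$ be the linear $*$-category with a left action of $\cD$ which is freely generated by two objects $H_+$ and $H_-$, shaded $(+,+)$ and $(-,-)$, and by morphisms
\[
c_k:FH_+\to EH_-\qquad(k=1,2,\dots).
\]

A \emph{tensor} is a morphism $T:YH\to H'$, where $Y$ is a sequence of strings and $H,H'\in\{H_+,H_-\}$.
The strings of $Y$ are its \emph{legs}.
By bending strings we regard every morphism as a tensor.
The concatenation of tensors is $T\cdot T':=T\circ(1_Y\otimes T')$, and $\bar T$ is the tensor obtained by bending $T^*$.
We have $\overline{T\cdot T'}=\bar T'\cdot\bar T$.
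Every tensor is a sum of alternating words in the letters $c_k$ and $\bar c_k$, composed with morphisms of $\cD$.

For a word $W$, set
\begin{equation}\label{wick}
\EE(W):=\sum_\pi t_\pi\boxtimes t_\pi .
\end{equation}
Here $\pi$ runs over the noncrossing pairings of the letters which match each $c_k$ with a $\bar c_k$, and $t_\pi$ is the corresponding diagram of caps.
Extend $\EE$ to all morphisms so that it commutes with bending and with composition by morphisms of $\cD$.
Let $\Tr(a)$ be the number obtained by closing all strings of $\EE(a)$.

This is the construction of \cite{GJS}, applied to $\cD$ as in \cite{BHP}.
Indeed, consider the full Fock space over $\bigoplus_k(\bar EF\oplus E\bar F)$, and let $c_k$ act as the creation of the $k$th copy of $\bar EF$ plus the annihilation of the $k$th copy of $E\bar F$.
Then $\EE$ is the vacuum expectation, so $\Tr$ is positive and the $c_k$ are bounded.
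It is a trace because the set of noncrossing pairings is invariant under rotation.
Let $\cG$ be the weak closure of $\cG_0$ in the GNS representation, and let $\cG^\omega$ be its tracial ultrapower.
Their endomorphism algebras are finite von Neumann algebras.
All the operations above extend to them, and $\EE$ still takes values in the finite dimensional morphism spaces of $\cD$.

In this section and the next, we write $\langle a,b\rangle:=\Tr(ab^*)$ and $\|a\|:=\langle a,a\rangle^{1/2}$.
Bending preserves this inner product, and $\langle\bar T,\bar T'\rangle=\langle T',T\rangle$.
For $\nu=1,2$, let $\Pi_\nu$ be the orthogonal projection which attaches a Jones--Wenzl projection to all the legs of colour $\nu$ of a tensor.
Let $C_\nu$ be the operation which joins the last two legs of colour $\nu$.

An \emph{even matrix} is a morphism $FH_+\to EH_-$, and an \emph{odd matrix} is a morphism $\bar FH_-\to\bar EH_+$.
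Thus a matrix has one leg of colour $1$, its row, and one leg of colour $2$, its column.
If $z$ is a matrix, then $\bar z$ is a matrix of the other parity.
Juxtaposition will mean composition of morphisms, so that
\begin{equation}\label{products}
yz^*=C_2(y\cdot\bar z),\qquad y^*z=C_1(\bar y\cdot z).
\end{equation}
Each of $c_1^*c_1$, $c_1c_1^*$, $\bar c_1^*\bar c_1$ and $\bar c_1\bar c_1^*$, divided by $\delta$, has the Catalan numbers as its moments, and hence has no kernel.
So $\cG$ contains unitary matrices of both parities.

\begin{lemm}\label{facts}
Let $z$ be a unitary matrix and $T$ a tensor, with shadings for which the expressions below make sense.

\textup{(1)} If $T$ has $n$ legs of colour $1$ and $\Pi_1T=T$, then $\|\Pi_1(T\cdot z)\|^2=\beta_n\|T\|^2$.
The same holds for colour $2$, with $\bar z$ in place of $z$.

\textup{(2)} We have $\|C_1(T\cdot z)\|=\|T\|$ and $\|C_2(T\cdot\bar z)\|=\|T\|$.

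\textup{(3)} If $T$ has $n+2$ legs of colour $\nu$, and is unchanged by attaching $f_{n+1}$ to the first $n+1$ of them, then $\|(1-\Pi_\nu)T\|^2=\beta_n^{-1}\|C_\nu T\|^2$.
\end{lemm}
\begin{proof}
In the diagram for the squared norm in (1), the two copies of $z$ cancel by unitarity and (\ref{products}).
This closes the last string of $f_{n+1}$.
The operations in (2) are compositions with the unitaries $1\otimes z$ and $1\otimes z^*$.
Statement (3) is (\ref{wenzl}).
\end{proof}

\section{Approximate biunitaries from the second variation}\label{variation}
This section proves the following proposition.

\begin{prop}\label{biunitary}
Assume that $\delta\geq4$.
For every $\epsilon>0$ there is an even matrix $z$ in $\cG_0$ with $\|z^*z-1\|<\epsilon$ and $\|\bar z\bar z^*-1\|<\epsilon$.
\end{prop}

Consider the infimum of
\[
\|z_0-\bar z_1\|^2=2\delta-2\re\langle z_0,\bar z_1\rangle
\]
over all even unitary matrices $z_0$ and odd unitary matrices $z_1$.
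It is the same in $\cG$ and in $\cG^\omega$, because unitaries lift, and it is attained in $\cG^\omega$.
Fix a minimizing pair.
It suffices to show that $z_0=\bar z_1$.
The proposition then follows from Kaplansky's density theorem, since $z\mapsto\bar z$ is bounded for the operator norm.

Represent $z_0$ and $z_1$ by bounded sequences in $\cG_0$.
Let $c\in\cG^\omega$ be represented by a sequence of generators whose $n$th term does not occur in the $n$th terms of these two sequences.
Consider a word consisting of two letters from $\{c,\bar c\}$ and of tensors in the $C^*$-category generated by $z_0$ and $z_1$.
By (\ref{wick}), we have the following rule.

\medskip
$(*)$ If the two letters are equal, then $\EE$ of the word vanishes.
Otherwise $\EE$ of the word is unchanged if we remove the two letters, join their legs, and replace the tensor $T$ between them by $\EE(T)$.
\medskip

Set $z_{n+2}:=z_n$ for $n\geq0$.
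For a matrix $a$ of the parity of $n$, define
\begin{gather*}
S_n:=z_n\bar z_{n+1}^*,\qquad S_n':=\bar z_{n+1}^*z_n,\\
J_na:=\overline{z_na^*z_n},\qquad
\Lambda_n(a):=\langle S_na,a\rangle+\langle aS_n',a\rangle .
\end{gather*}

\begin{lemm}\label{hessian}
The morphisms $S_n$ and $S_n'$ are self-adjoint.
Let $a$ be an even matrix and $b$ an odd matrix, each a sum of terms built from $z_0$, $z_1$ and exactly one letter $c$, with no $\bar c$.
Then
\[
2\re\big(\langle J_0a,b\rangle+\langle J_1b,a\rangle\big)\leq\Lambda_0(a)+\Lambda_1(b).
\]
\end{lemm}
\begin{proof}
The maximized quantity $\re\langle z_0,\bar z_1\rangle$ equals $\re\Tr(S_n)$ for each $n$.
Replacing $z_n$ by $e^{ith}z_n$ with $h$ self-adjoint shows that $S_n=S_n^*$.
Then $S_n'=z_n^*S_nz_n$ is self-adjoint as well.

Next, replace $z_0$ by the unitary $z_0\exp(t(z_0^*a-a^*z_0))$, which equals
\[
z_0+t\big(a-\overline{J_0a}\big)-\frac{t^2}2\big(aa^*z_0+z_0a^*a\big)
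+\frac{t^2}2\big(az_0^*a+z_0a^*z_0a^*z_0\big)+O(t^3).
\]
Perturb $z_1$ in the same way, using $-b$.
By $(*)$, the coefficient of $t^2$ in $\re\langle z_0,\bar z_1\rangle$ is
\[
\re\big(\langle J_0a,b\rangle+\langle J_1b,a\rangle\big)-\tfrac12\Lambda_0(a)-\tfrac12\Lambda_1(b).
\]
At a maximum it cannot be positive.
\end{proof}

Our test vectors are built from the words $z_0\cdot z_1\cdot z_0\cdots$.
Fix an element $w_0\in\mathrm{End}(H_-)$ of the $C^*$-category generated by $z_0$ and $z_1$, with $\|w_0\|=1$.
We define unit vectors $w_n=\Pi_1\Pi_2w_n$, with $n$ legs of each colour, by
\begin{gather*}
A_n:=\beta_n^{-1/2}\,\Pi_1(w_n\cdot z_n),\qquad
B_n:=\beta_n^{-1/2}\,\Pi_1(w_n\cdot\bar z_{n+1}),\\
t_n:=\|\Pi_2A_n\|,\qquad w_{n+1}:=t_n^{-1}\Pi_2A_n .
\end{gather*}
The next lemma shows that $t_n\neq0$.
Set
\begin{gather*}
\ell_n:=\|(1-\Pi_2)A_n\|,\qquad k_n:=\|(1-\Pi_2)B_n\|,\\
d_n:=\|A_n-B_n\|,\qquad s_n:=\re\langle A_n,B_n\rangle .
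\end{gather*}
By Lemma \ref{facts} (1), $\|A_n\|=1$ and $\|\Pi_2B_n\|\leq1$.
Hence
\begin{equation}\label{basic}
t_n^2+\ell_n^2=1,\qquad\|B_n\|^2\leq1+k_n^2,\qquad 2(1-s_n)\geq d_n^2-k_n^2 .
\end{equation}

\begin{lemm}\label{recursion}
We have $\ell_n\leq1/2$ and $k_n\leq5/32$ for all $n$.
For every $L$,
\[
\sum_{n=0}^L\ell_n^2\leq\frac{25}{121}\sum_{n=0}^Ld_n^2,\qquad
\sum_{n=0}^L(1-s_n-2\ell_n^2)\geq\frac1{14}\sum_{n=0}^Ld_n^2 .
\]
\end{lemm}
\begin{proof}
Assuming that $t_n\neq0$, we first show that
\begin{equation}\label{step}
t_nk_{n+1}\leq q\ell_n,\qquad t_n\ell_{n+1}\leq q\big(\ell_n+\min\{d_n,\|B_n\|\}\big).
\end{equation}
Set $y=(1-\Pi_2)A_n$, so that $t_nw_{n+1}=A_n-y$ and $\|y\|=\ell_n$.
By Lemma \ref{facts} (3) and the inequality $(\beta_n\beta_{n+1})^{-1/2}\leq q$,
\[
t_nk_{n+1}\leq q\,\|\Pi_1C_2((A_n-y)\cdot\bar z_n)\|,\qquad
t_n\ell_{n+1}\leq q\,\|\Pi_1C_2((A_n-y)\cdot z_{n+1})\| .
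\]
The tensor $C_2(z_n\cdot\bar z_n)=z_nz_n^*$ is a cap of colour $1$, so $\Pi_1C_2(A_n\cdot\bar z_n)=0$.
With Lemma \ref{facts} (2), this gives the first inequality of (\ref{step}).

The equality $S_n=S_n^*$ means that $C_2(z_n\cdot z_{n+1})=C_2(\bar z_{n+1}\cdot\bar z_n)$.
Therefore
\[
\Pi_1C_2(A_n\cdot z_{n+1})=\Pi_1C_2(B_n\cdot\bar z_n)=\Pi_1C_2((B_n-A_n)\cdot\bar z_n),
\]
and this vector has norm at most $\min\{d_n,\|B_n\|\}$.
If $n=0$, then $y=0$.
If $n\geq1$, the legs of colour $2$ of $y$ are supported on the projection $p=f_n\otimes1-f_{n+1}$.
Closing the last string of $p$ gives $(\delta-\beta_n)f_n=\beta_{n-1}^{-1}f_n$.
So $C_2$ has norm $\beta_{n-1}^{-1/2}$ at most on tensors supported on $p\otimes1$, and
\[
\|C_2\Pi_1(y\cdot z_{n+1})\|^2\leq\beta_{n-1}^{-1}\|\Pi_1(y\cdot z_{n+1})\|^2
=\beta_{n-1}^{-1}\beta_{n+1}\ell_n^2\leq\ell_n^2 .
\]
This proves (\ref{step}).

Since $\delta\geq4$, we have $q\leq2-\sqrt3$.
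Also $\ell_0=k_0=0$.
Suppose that $\ell_n\leq1/2$ and $k_n\leq5/32$.
By (\ref{basic}), $q/t_n\leq5/16$ and $\|B_n\|\leq11/10$.
Then (\ref{step}) gives $k_{n+1}\leq5/32$ and $\ell_{n+1}\leq\frac5{16}\cdot\frac{16}{10}=\frac12$.
So these bounds hold for all $n$, and
\[
k_{n+1}\leq\tfrac5{16}\ell_n,\qquad\ell_{n+1}\leq\tfrac5{16}(\ell_n+d_n).
\]
The triangle inequality in $\ell^2(\{0,\dots,L\})$ now gives $\sum\ell_n^2\leq(5/11)^2\sum d_n^2$ and $\sum k_n^2\leq\frac1{10}\sum\ell_n^2$.
The last assertion follows from (\ref{basic}), because $\frac12-\frac{41}{20}\cdot\frac{25}{121}>\frac1{14}$.
\end{proof}

The situation is symmetric under exchanging the two colours, $H_+$ with $H_-$, $c$ with $\bar c$, and $z_n$ with $\bar z_n$.
Indeed, $\bar z_n$ with its row and column exchanged is the unitary $z_n^*$, and $S_n$ becomes $S_n'$.
Starting from a unit vector $w_0'\in\mathrm{End}(H_+)$ of the same $C^*$-category, we thus obtain vectors $w_n'$, proportional to $\Pi_1\Pi_2(w_0'\cdot\bar z_0\cdots\bar z_{n-1})$, and numbers $t_n',\ell_n',d_n',s_n'$.
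Lemma \ref{recursion} holds for them as well.

\begin{lemm}\label{summable}
The sequences $(d_n)$, $(d_n')$, $(\ell_n)$ and $(\ell_n')$ are square summable.
\end{lemm}
\begin{proof}
We label legs of colour $1$ by $i$'s and legs of colour $2$ by $j$'s.
A repeated label means that the two legs are joined.
For tensors $w,w'$ with $n\geq1$ legs of each colour, define the matrix
\[
\{w,w'\}_{i_n,j_n}:=\overline{w_{i_0\dots i_{n-1},\,j_1\dots j_n}}\cdot c_{i_0,j_0}\cdot w'_{i_1\dots i_n,\,j_0\dots j_{n-1}} .
\]
The bar reverses the order of the legs, so strings of the same colour do not cross.
Since $(J_na)_{i,j}=(\bar z_n)_{i',j}\cdot a_{i',j'}\cdot(\bar z_n)_{i,j'}$, we have
\[
J_n\{w,w'\}=\{w\cdot z_n,\,w'\cdot\bar z_n\}.
\]
Let $v,v'$ have $m\geq1$ legs of each colour, and write $\EE(v'^*\circ w')=\sum g\boxtimes h$.
Let $\mathrm{tr}_l$ and $\mathrm{tr}_r$ close the leftmost and the rightmost string of a diagram.
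By $(*)$,
\begin{equation}\label{gram}
\langle\{w,w'\},\{v,v'\}\rangle
=\sum\big\langle v\circ\big((1\otimes\mathrm{tr}_rg)\boxtimes(\mathrm{tr}_lh\otimes1)\big),\,w\big\rangle .
\end{equation}
Set $a_n:=[n]\{w_n,w_n'\}$ for $n\geq1$.

We first compute $\langle J_na_n,a_m\rangle$.
Here we may take $g=f_mg(f_n\otimes1)$, which forces $g=0$ unless $m=n\pm1$.
If $m=n-1$, then $n\geq2$ and $g$ is a multiple of $f_n\otimes1$ followed by a cap on the last two strings.
Closing the rightmost string then puts a cap on $f_n$, so $\mathrm{tr}_rg=0$.
If $m=n+1$, then $\sum g\boxtimes h$ is a multiple of $f_{n+1}\boxtimes f_{n+1}$.
By taking traces, the multiple is $\beta_n^{1/2}t_n'[n+2]^{-2}$.
Hence (\ref{gram}) gives
\begin{equation}\label{hop}
\langle J_na_n,a_m\rangle=
\begin{cases}
\dfrac{[n]}{[n+1]}\,\beta_nt_nt_n'=(1-[n+1]^{-2})\,t_nt_n'&(m=n+1),\\
0&(m\neq n+1).
\end{cases}
\end{equation}

Next, consider $\langle S_na_n,a_m\rangle=\langle\bar z_{n+1}^*a_n,z_n^*a_m\rangle$, where $m-n$ is even.
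By $(*)$ it vanishes for $m\neq n$, because $\EE(w_m'^*\circ w_n')=0$.
For $m=n$ we have $\EE(w_n'^*\circ w_n')=[n+1]^{-2}f_n\boxtimes f_n$.
The computation is that of (\ref{gram}), except that the leg $i_n$ is now attached to the extra letter instead of being closed.
Thus
\[
\langle S_na_n,a_n\rangle
=\frac{[n]}{[n+1]}\big\langle(w_n\cdot z_n)\circ((1\otimes f_n)\boxtimes1),\,w_n\cdot\bar z_{n+1}\big\rangle .
\]
Both $w_n\cdot z_n$ and $w_n\cdot\bar z_{n+1}$ have norm $\delta^{1/2}$.
So by (\ref{angle}), this real number is $s_n+O(q^{2n})$.
The symmetry described before the lemma takes the definition of $\{w,w'\}$ to that of $\overline{\{w',w\}}$.
It shows that $\langle a_nS_n',a_m\rangle$ vanishes for $m\neq n$ and equals $s_n'+O(q^{2n})$ for $m=n$.

Let $a$ and $b$ be the sums of the $a_n$ with $1\leq n\leq L$ and with $n$ even and odd, respectively.
By Lemma \ref{hessian} and (\ref{hop}),
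\[
2\sum_{n=1}^{L-1}t_nt_n'\leq\sum_{n=1}^L(s_n+s_n')+K,
\]
where $K$ does not depend on $L$.
Since $t_nt_n'\geq1-\ell_n^2-\ell_n'^2$, the sums
\[
\sum_{n=0}^L(1-s_n-2\ell_n^2)+\sum_{n=0}^L(1-s_n'-2\ell_n'^2)
\]
are bounded above.
Now apply Lemma \ref{recursion}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{biunitary}]
Set $r_n:=z_n-\bar z_{n+1}$, so that $\bar r_{n+1}=-r_n$.
Suppose that $r_1\neq0$.
Regard $r_1$ as a tensor, that is, as a morphism into $H_+$, and set $x:=(r_1\circ r_1^*)^{1/2}\in\mathrm{End}(H_+)$.
Then $\|T\cdot r_1\|=\|T\cdot x\|$ for every tensor $T$.
We apply the lemmas above with $w_0=1$ and $w_0'=x/\|x\|$.

First we bound $\|w_n\cdot r_n\|$ from below.
Since $\beta_0\cdots\beta_{n-1}=[n+1]$,
\[
W_n:=\Pi_1\Pi_2(z_0\cdot z_1\cdots z_{n-1})=[n+1]^{1/2}\,t_0\cdots t_{n-1}\,w_n .
\]
If $n$ is odd, the sequence $z_0,\dots,z_{n-1}$ is a palindrome, and so
\[
\overline{W_n\cdot x}=\Pi_1\Pi_2(x\cdot\bar z_0\cdots\bar z_{n-1})
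=\|x\|\,[n+1]^{1/2}\,t_0'\cdots t_{n-1}'\,w_n' .
\]
As $\sum\ell_k'^2<\infty$ and $\ell'_k\leq1/2$, it follows that
\begin{equation}\label{lower}
\|w_n\cdot r_n\|\geq\|x\|\prod_{k=0}^\infty t_k'>0\qquad(n\text{ odd}).
\end{equation}

We now show that $\|w_n\cdot r_n\|\to0$.
We have $\|\Pi_1(w_n\cdot r_n)\|=\beta_n^{1/2}d_n\to0$.
Set $D_n:=\beta_n^{-1/2}\Pi_2(w_n\cdot\bar z_{n+1})$, which is a unit vector.
Since $d_n\to0$ and $\ell_n\to0$, its projection $\Pi_1D_n=\Pi_2B_n$ is at distance $o(1)$ from the unit vector $w_{n+1}$.
Hence $\|D_n-w_{n+1}\|\to0$, and Lemma \ref{facts} (3) gives
\[
\|(1-\Pi_1)(w_{n+1}\cdot r_{n+1})\|=\beta_n^{-1/2}\|C_1(D_n\cdot r_{n+1})\|+o(1).
\]
The morphism $z_{n+1}^*r_{n+1}=1-S'_{n+1}$ is self-adjoint.
By (\ref{products}), this means that $C_1(\bar z_{n+1}\cdot r_{n+1})=-C_1(r_n\cdot z_{n+1})$.
Therefore
\[
C_1(D_n\cdot r_{n+1})=-\beta_n^{-1/2}\,C_1\big(\Pi_2(w_n\cdot r_n)\cdot z_{n+1}\big).
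\]
By Lemma \ref{facts} (2), we conclude that
\[
\|w_{n+1}\cdot r_{n+1}\|\leq q\,\|w_n\cdot r_n\|+o(1).
\]
So $\|w_n\cdot r_n\|\to0$, which contradicts (\ref{lower}).
Thus $z_0=\bar z_1$.
\end{proof}

\section{Approximation in $\cR\mathbin{\bar\otimes}M$}\label{transfer}
Let $Q\subset P$ and $N\subset M$ be as in Theorem \ref{embedding}.
Set
\[
\cR:=P*_Q\big(Q\mathbin{\bar\otimes}L(\mathbf F_\infty)\big),\qquad
\cN:=\cR\mathbin{\bar\otimes}N,\qquad\cM:=\cR\mathbin{\bar\otimes}M,
\]
and identify $P$ with $P\otimes1\subset\cN$.
From now on $\|\cdot\|$ is the operator norm.

\begin{prop}\label{stable}
For $0<\epsilon<1$, there is a unitary $u\in Q'\cap\cM$ with
\[
\|E_{\cN}(u^*xu)-E_Q(x)\|_1\leq4\epsilon\|x\|\qquad(x\in P).
\]
\end{prop}
\begin{proof}
We represent $\cG_0$ by bimodules, which we regard as right Hilbert modules.
Set $H_+={}_Q\cN_{\cN}$ and $H_-={}_P\cM_{\cM}$.
Let $E$ and $\bar E$ act by tensoring on the left with ${}_QP_P$ and ${}_PP_Q$.
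The two caps of colour $1$ are
\[
P\otimes_PP\ni x\otimes y\mapsto\delta^{1/2}E_Q(xy),\qquad
P\otimes_QP\ni x\otimes y\mapsto\delta^{-1/2}xy .
\]
Together with their adjoints they satisfy the zigzag relations, and both loops have the value $\delta$ by the Markov property.
Let $F$ and $\bar F$ act by tensoring on the right with ${}_{\cN}\cM_{\cM}$ and ${}_{\cM}\cM_{\cN}$, with caps given by the same formulas.
Then $FH_+=EH_-={}_Q\cM_{\cM}$.
So an even matrix is the left multiplication by an element of $Q'\cap\cM$.
Any choice of such elements for the $c_k$ defines a $*$-functor $\Phi$ on $\cG_0$.

Let $\{m_l\}$ be a basis of $N\subset M$, and let $\{\gamma_{k,l}\}$ be a free family of circular elements of variance $1$ in $L(\mathbf F_\infty)$.
We choose
\[
\Phi(c_k):=\delta^{-1/2}\sum_l\gamma_{k,l}\otimes m_l .
\]
For $a\in\mathrm{End}_{\cG_0}(H_+)$ we have $\Phi(a)\in Q'\cap\cN$.
We claim that, for fixed $a$,
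\begin{equation}\label{moments}
\tau(\Phi(a))\to\Tr(a)\quad\text{as}\quad\Big\|\sum_lm_l^*m_l-\lambda\Big\|\to0 .
\end{equation}

We may assume that $a$ is a word $\bar c_{k_1}\cdot c_{k_2}\cdots c_{k_{2n}}$ composed with a morphism of $\cD$.
The image of the word is
\[
\delta^{-n}\sum_{l_1,\dots,l_{2n}}
(\bar\gamma_{k_1,l_1}\cdot\gamma_{k_2,l_2}\cdots\gamma_{k_{2n},l_{2n}})\otimes
(\bar m_{l_1}\cdot m_{l_2}\cdots m_{l_{2n}}),
\]
where the first factor has only legs of colour $1$ and the second has only legs of colour $2$.
As tensors, the letters are the maps
\begin{align*}
\gamma&:x\otimes r\mapsto\delta^{-1/2}x\gamma r,&\bar\gamma&:x\otimes r\mapsto\gamma^*xr&&(x\in P,\ r\in\cR),\\
m_l&:y\mapsto m_ly,&\bar m_l&:y\mapsto\delta^{1/2}E_N(m_l^*y)&&(y\in M).
\end{align*}

The $\gamma_{k,l}$ form a $P$-valued circular system with covariance $E_Q$ (see \cite{Sh}).
That is, $E_P$ of a monomial in the $\gamma_{k,l}$, their adjoints and elements of $P$ is a sum over the noncrossing pairings which match each $\gamma_{k,l}$ with a $\gamma_{k,l}^*$, and each pair applies $E_Q$ to what it encloses.
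By the formulas above, a pair in which $\gamma$ comes first gives a cap, and a pair in which $\bar\gamma$ comes first gives $\delta^{-1}$ times a cap.
Let $\nu(\pi)$ be the number of pairs of the second kind in a pairing $\pi$.
Then the expectation of the first factor is $\sum_\pi\delta^{-\nu(\pi)}t_\pi$, where $\pi$ runs over the noncrossing pairings which match equal indices $(k,l)$.

In the second factor, $\sum_lm_l\cdot\bar m_l$ is $\delta$ times a cap, because $\{m_l\}$ is a basis.
The tensor $\sum_l\bar m_l\cdot m_l$ is the map $y\mapsto\delta^{1/2}E_N(\sum_lm_l^*m_ly)$, and it tends in norm to $\delta^2$ times a cap.
Since $\sum_lm_lm_l^*$ and $\sum_lm_l^*m_l$ stay bounded, so do the maps $T\mapsto\sum_lm_l\cdot T\cdot\bar m_l$ and $T\mapsto\sum_l\bar m_l\cdot T\cdot m_l$.
Fix $\pi$ and sum the second factor over the indices compatible with $\pi$, starting from the innermost pairs.
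The result tends in norm to $\delta^{n+\nu(\pi)}t_\pi$.
The powers of $\delta$ cancel, and we recover (\ref{wick}).
This proves (\ref{moments}).

Now take $z$ as in Proposition \ref{biunitary}, and set $Z=\Phi(z)\in Q'\cap\cM$ and $D=\Phi(\bar z\bar z^*-1)$.
Closing the string of an endomorphism $T$ of $FH_+$ gives $\delta E_{\cN}(T)$.
Closing the string of an endomorphism $T$ of $\bar EH_+=P\otimes_Q\cN$ gives $\delta\langle\xi,T\xi\rangle_{\cN}$, where $\xi=1\otimes1$.
So by (\ref{moments}) and Lemma \ref{frame} (1), we can choose the basis such that
\[
\|Z^*Z-1\|_2<\epsilon,\qquad\tau(\langle D\xi,D\xi\rangle_{\cN})<\epsilon^2 .
\]
The morphism $\Phi(\bar z^*):P\otimes_Q\cN\to\cM$ is given by $x\otimes y\mapsto xZy$.
Hence
\[
E_{\cN}(Z^*xZ)-E_Q(x)=\langle D\xi,x\otimes1\rangle_{\cN},
\]
and the $2$-norm of this element is at most $\epsilon\|x\|$.
Write $Z=u|Z|$ with a unitary $u$ of the finite algebra $Q'\cap\cM$.
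Then $\|Z-u\|_2<\epsilon$, so $\|Z^*xZ-u^*xu\|_1\leq3\epsilon\|x\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
For each $n$, write
\[
(N\subset M)=\mathrm{Mat}_n(\mathbf C)\otimes(N_n\subset M_n).
\]
By Lemma \ref{frame} (2), the ultraproduct $\hat N\subset\hat M$ of the inclusions $N_n\subset M_n$ is extremal of index $\lambda$.
Brown--Dykema--Jung \cite{BDJ} proved that a free product of $R^\omega$-embeddable tracial algebras, amalgamated over an AFD subalgebra, is $R^\omega$-embeddable.
So $\cR$ embeds into $\prod_\omega\mathrm{Mat}_n(\mathbf C)$.
This gives a trace preserving inclusion $\cR\mathbin{\bar\otimes}\hat M\subset M^\omega$ on which $E_{N^\omega}$ restricts to $\mathrm{id}\otimes E_{\hat N}$.

Apply Proposition \ref{stable} to $\hat N\subset\hat M$.
Since $u$ commutes with $Q$, the embedding $\theta_\epsilon=\Ad u^*:P\to M^\omega$ satisfies
\[
\|E_{N^\omega}(\theta_\epsilon(x))-\theta_\epsilon(E_Q(x))\|_1\leq4\epsilon\|x\| .
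\]
As $P$ has separable predual, a diagonal argument with $\epsilon\to0$ yields $\theta$.
Finally, if $\{x_l\}$ is a basis of $Q\subset P$, then $\sum_l\theta(x_l)e_{N^\omega}\theta(x_l)^*$ is a projection of trace $1$.
So $\{\theta(x_l)\}$ is a basis.
\end{proof}

\section{The proof of the main theorem}
It remains to deal with the difference of the two indices.
We do this by attaching a path to the inclusion $\sigma(R)\subset R$.

\begin{lemm}\label{path}
Assume condition \textup{(1)} of Theorem \ref{main}.
Then there are a Markov inclusion $Q\subset P$ of index $\lambda$, where $P$ is AFD with separable predual, and a projection $p_0\in Q$ such that $p_0Qp_0\subset p_0Pp_0$ is isomorphic to $\sigma(R)\subset R$.
\end{lemm}
\begin{proof}
Let $I\subset\{0,1,\dots\}$ be the set of $n$ for which $\alpha_n$ is defined.
For each even $n\in I$, take an AFD factor $P_n$ of type $\mathrm{II}_1$ whose unit is a sum of projections $p_n+p_{n+1}$.
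Here $p_n=0$ if $n\notin I$.
Set $P=\bigoplus_nP_n$.
We choose the projections and the trace so that, before normalization,
\[
\tau(p_0)=1,\qquad\tau(p_n)=2^{-n}(1-\alpha_n),\quad\tau(p_{n+1})=2^{-n}\alpha_n\qquad(n\in I\text{ odd}).
\]
Identify $p_0Pp_0$ with $R$.
For odd $n\in I$, let $\vartheta_n:p_nPp_n\to p_{n+1}Pp_{n+1}$ be an isomorphism, or the zero map if $p_{n+1}=0$.
Set
\[
Q:=\sigma(R)\oplus\bigoplus_{n\in I\text{ odd}}\{x+\vartheta_n(x)\mid x\in p_nPp_n\}.
\]
For $n\in I\setminus\{0\}$ and $y\in P$, we have $p_nE_Q(p_ny)=\kappa_np_nyp_n$, where
\[
\kappa_n=1-\alpha_n=\frac1{\lambda\alpha_{n-1}}\quad(n\text{ odd}),\qquad
\kappa_n=\alpha_{n-1}=\frac1{\lambda(1-\alpha_n)}\quad(n\text{ even}).
\]

For $n\in I$, choose partial isometries $v_{n,i}\in Pp_n$ whose range projections add up to the central support of $p_n$ in $P$.
By Lemma \ref{sequence}, their number can be bounded independently of $n$.
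Let $\{x_l\}$ be a basis of $\sigma(R)\subset R$.
Consider the families $X_0=\{v_{0,i}x_l\}_{i,l}$ and $X_n=\{\kappa_n^{-1/2}v_{n,i}\}_i$ for $n\geq1$.
Then $\sum_{m\in X_n}mE_Q(m^*y)=yp_n$ for all $y\in P$.
For distinct $n$ of the same parity, the projections $p_n$ belong to different central summands of both $P$ and $Q$.
So we may add up the families $X_n$ of each parity term by term, and this gives a finite basis of $Q\subset P$.

On $P_n$, the family $X_n$ contributes $\lambda(1-\alpha_n)$ to $\sum mm^*$.
This includes $n=0$, where $\lambda(1-\alpha_0)=\mu$.
The family $X_{n+1}$, which is empty if $n+1\notin I$, contributes $\lambda\alpha_n$.
Hence $\sum mm^*=\lambda$.
\end{proof}

\begin{proof}[Proof of implication \textup{(1)} $\Rightarrow$ \textup{(2)} of Theorem \ref{main}]
Take $Q\subset P$ and $p_0$ as in Lemma \ref{path}, with the trace normalized.
Let $N\subset M$ be the amplification of $\rho(R)\subset R$ by $\tau(p_0)^{-1}$.
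It is extremal, and there is a projection $p\in N$ of trace $\tau(p_0)$ such that $pNp\subset pMp$ is $\rho(R)\subset R$.
Take $\theta:P\to M^\omega$ as in Theorem \ref{embedding}.
After conjugating by a unitary of $N^\omega$, we may assume that $\theta(p_0)=p$.
Then $\theta$ restricts to a unital embedding $\theta:R\to R^\omega$ which satisfies (\ref{square}).

Any two unital embeddings of $R$ into the ultrapower of a $\mathrm{II}_1$ factor are unitarily conjugate.
We use this twice.
First, $\theta\circ\sigma$ and $\rho$ take values in $\rho(R)^\omega$.
Conjugating $\theta$ by a unitary of $\rho(R)^\omega$ preserves (\ref{square}), so we may assume that $\theta\circ\sigma=\rho$.
Second, there is a unitary $u=(u_n)_n\in R^\omega$ with $\theta(x)=u^*xu$ for $x\in R$.
Then
\[
u\rho(x)u^*=\sigma(x),\qquad
E_{\rho(R)^\omega}(u^*xu)=\theta(\sigma(\phi_\sigma(x)))=\rho(\phi_\sigma(x))
\]
for $x\in R$.
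Since $\phi_{\Ad u_n\circ\rho}(x)=\phi_\rho(u_n^*xu_n)$, these equalities say that $\Ad u_n\circ\rho\to\sigma$ strongly$^*$ along $\omega$.
By separability, a subsequence converges.
\end{proof}

\begin{rema}
The extremality of $\rho$ cannot be dropped.
Suppose that (3) holds with $\mu=\lambda$ and with $\sigma$ extremal, and let $\theta$ be as in (\ref{square}).
It sends a basis $\{m_l\}$ of $\sigma(R)\subset R$ to a basis of $\rho(R)^\omega\subset R^\omega$.
For $x\in\rho(R)'\cap R$, the element $y=\theta^{-1}(E_{\theta(R)}(x))$ commutes with $\sigma(R)$.
So the scalar $\sum_l\theta(m_l)x\theta(m_l)^*$ equals $\sum_lm_lym_l^*=\lambda\tau(y)=\lambda\tau(x)$.
Hence $\rho$ must be extremal.
\end{rema}

\end{document}
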